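\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}

\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\G}{G_2}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Id}{Id}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathbb{H}}
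\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}

\title{Integral geometry under $\Sp(n)$, $\Sp(n)\cdot\U(1)$ and $\Sp(n)\cdot\Sp(1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hadwiger-type theorem, in every dimension, for the three quaternionic series of groups acting transitively on a sphere. The $\Sp(n)$-invariant, translation invariant continuous valuations have a basis of monomials in $21$ explicit valuations. We present the algebra by generators and relations and obtain the principal kinematic formula as a finite sum.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a Euclidean vector space of dimension $N$. A valuation is a complex valued function $\mu$ on the compact convex subsets of $V$ such that
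\begin{displaymath}
\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)
\end{displaymath}
whenever $K\cup L$ is convex. The continuous and translation invariant valuations form a space $\Val=\bigoplus_{k=0}^N\Val_k$, graded by the degree of homogeneity. If a compact group $G\subset\SO(V)$ is transitive on the unit sphere, then the subspace $\Val^G$ of invariant elements is a finite-dimensional algebra by the work of Alesker \cite{ale04a}. The connected groups of this kind are
\begin{equation}\label{eq_list}
\begin{gathered}
\SO(n),\ \U(n),\ \SU(n),\ \Sp(n),\ \Sp(n)\cdot\U(1),\ \Sp(n)\cdot\Sp(1),\\
\G,\ \Spin(7),\ \Spin(9).
\end{gathered}
\end{equation}
Bernig \cite{be11} formulated three problems for each of them.
\begin{enumerate}
\item[(i)] Prove a {\bf Hadwiger-type theorem}, that is, find the dimension and a geometric basis of $\Val^G$.
\item[(ii)] Find the {\bf algebra structure} of $\Val^G$.
\item[(iii)] Find the {\bf kinematic formulas} of $G$.
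\end{enumerate}

For $\SO(n)$ the answers are classical. The group $\U(n)$ was treated by Alesker \cite{ale03}, Fu \cite{fu06} and Bernig--Fu \cite{befu11}, and $\SU(n)$ by Bernig \cite{be09}. The main results of \cite{be11} solve the problems for $\G$ and $\Spin(7)$. For $\Spin(9)$, the dimension is due to Bernig--Voide \cite{bevo16}, and the basis, the algebra and the principal kinematic formula to Kotrbat\'y--Wannerer \cite{kowa_oct}.

This leaves the three quaternionic series. Bernig \cite{be12} found a combinatorial formula for the dimensions, and a rational Poincar\'e series in the limit $n\to\infty$. Apart from the case $n=1$, which belongs to the unitary theory, problems (i)--(iii) have been solved only for $\Sp(2)\cdot\Sp(1)$, by Bernig--Solanes \cite{beso14,beso17}. To our knowledge, no basis was known for any other quaternionic group.

Here we treat all three series for all $n$, and thereby complete the list \eqref{eq_list}. Our kinematic formula holds for all groups in the list, including $\G$ and $\Spin(7)$.

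The restriction argument of \cite{be11} is not available, since the quaternionic groups are not $2$-transitive. Instead we work in an algebra of invariant double forms which does not depend on $n$. The dependence on $n$ turns out to be governed by one number, the degree of a polynomial along a fixed direction in a space of $3\times3$ matrices.

Several ingredients are taken from earlier work. The use of the fundamental theorems for $\Sp(n)$ comes from \cite{be12}. That convolution is a wedge product is due to Bernig--Fu \cite{befu06}; see also Berndtsson \cite{bern25}. Double forms were applied to the harmonic analysis of valuations by Kotrbat\'y--Wannerer \cite{kowa_harm}, and Proposition \ref{prop_pairing} is a version of their formula for the Poincar\'e pairing.

\section{Results}\label{sec_results}

We use the convolution product on $\Val^G$. Its unit is $\vol$, and it is graded by the {\it codegree}, which is $j$ on $\Val_{N-j}$. The Fourier transform identifies this algebra with the one given by the Alesker product. We write $S$ for the unit sphere of $V$ and $\omega_k$ for the volume of the unit ball in $\R^k$.

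Let $\xi$ be the coordinate vector of $V$, and let $\theta,\eta$ be two vectors whose $2N$ coordinates anticommute. A {\bf double form} is a smooth function of $\xi\in S$ with values in the exterior algebra $\Lambda(\theta,\eta)$, taken modulo $\langle\xi,\theta\rangle$ and $\langle\xi,\eta\rangle$. An example is $t:=\langle\theta,\eta\rangle$. For $u$ of bidegree $(N-1,N-1)$, define a function $[u]$ by $u=[u]\,t^{N-1}/(N-1)!$.

For $h\in C^\infty(S)$, let $\Pi h$ be the Hessian of the $1$-homogeneous extension of $h$, evaluated at $(\theta,\eta)$. A double form $u$ of bidegree $(j-1,j-1)$, $1\le j\le N$, defines a valuation $\phi_u$ of codegree $j$. On smooth bodies of positive curvature, with support function $h_K$, it is given by
\begin{equation}\label{eq_phi}
\phi_u(K)=\frac1{(N-j)!}\int_S[u\,(\Pi h_K)^{N-j}].
\end{equation}
On a polytope $P$ we have
\begin{equation}\label{eq_polytope}
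\phi_u(P)=\sum_{F,\ \dim F=N-j}\vol(F)\int_{S\cap \mathrm{nor}(P,F)}[u|_{W_F^\perp}].
\end{equation}
Here $W_F$ is the linear space parallel to the face $F$, and $\mathrm{nor}(P,F)\subset W_F^\perp$ is the normal cone. The bracket is formed in $W_F^\perp$. We set $\phi_u=0$ if $j>N$. The valuation $\phi_1$ is the surface area, and we denote it by $t$ as well.

Now let $V=\h^n$, so that $N=4n$. We write $V\otimes\C=U\oplus U$, where $(U,\Omega)$ is the standard $2n$-dimensional symplectic representation of $\Sp(n)$. The group $\Sp(1)$ acts on the two components of $v=(v^1,v^2)$, its subgroup $\U(1)$ acts diagonally, and
\begin{displaymath}
\langle v,w\rangle=\Omega(v^1,w^2)-\Omega(v^2,w^1).
\end{displaymath}
The complex span of the three K\"ahler forms has the basis
\begin{displaymath}
\kappa_1=\Omega(v^1,w^1),\quad \kappa_2=\Omega(v^1,w^2)+\Omega(v^2,w^1),\quad \kappa_3=\Omega(v^2,w^2).
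\end{displaymath}
For $a=1,2,3$ put
\begin{equation}\label{eq_variables}
\begin{gathered}
\beta_a=\kappa_a(\xi,\theta),\quad \gamma_a=\kappa_a(\xi,\eta),\\
x_a=\kappa_a(\theta,\theta),\quad y_a=\kappa_a(\theta,\eta),\quad z_a=\kappa_a(\eta,\eta).
\end{gathered}
\end{equation}
We define a symmetric $3\times3$ matrix $q$ of double forms and a double form $w$ by
\begin{displaymath}
q_{ab}=\tfrac12(\beta_a\gamma_b+\beta_b\gamma_a),\qquad
w=\sum\epsilon_{abc}\left(\beta_a\gamma_by_c-\tfrac12\beta_a\beta_bz_c-\tfrac12\gamma_a\gamma_bx_c\right).
\end{displaymath}

\begin{Definition}\label{def_generators}
The basic valuations are $t=\phi_1$, the valuations $c$ and $\sigma$, and the entries of the symmetric matrices $p,\nu,\rho$, where
\begin{displaymath}
p=\phi_q,\quad c=\tfrac13\phi_w,\quad \nu=\tfrac23\phi_{\adj q},\quad \rho=\phi_{wq},\quad \sigma=\tfrac13\phi_{\det q}.
\end{displaymath}
\end{Definition}

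Here $\adj$ denotes the adjugate matrix. The group $\Sp(1)$ acts on the indices through the special orthogonal group of the discriminant $\kappa_2^2-4\kappa_1\kappa_3$. Accordingly we split $p=sp_0+p'$, where
\begin{displaymath}
p_0=\begin{pmatrix}0&0&-\frac12\\0&1&0\\-\frac12&0&0\end{pmatrix},\qquad s=\tfrac13\tr(pp_0^{-1})=\tfrac13(p_{22}-4p_{13}).
\end{displaymath}
We attach a degree, which is the codegree, and a {\bf weight} to these elements, and extend both additively to products:
\begin{displaymath}
\begin{array}{c|cccccc}
&p'_{ab}&s&c&\nu_{ab}&\rho_{ab}&\sigma\\\hline
\deg&2&2&3&3&4&4\\
\wt&1&2&3&2&3&2
\end{array}
\end{displaymath}
A {\bf reduced monomial} is a monomial in $s,p'_{11},p'_{12},p'_{22},p'_{23},p'_{33}$, multiplied by one of the $16$ elements $1,c,\nu_{ab},\rho_{ab},\sigma,c\sigma$ $(a\le b)$.

\begin{Theorem} (Hadwiger-type theorem for $\Sp(n)$)\\ \label{thm_hadwiger}
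The valuations $t^ib$, where $b$ is a reduced monomial with
\begin{equation}\label{eq_range}
\wt b\le n,\qquad 0\le i\le 4n-2\deg b,
\end{equation}
form a basis of $\Val^{\Sp(n)}$. In particular,
\begin{displaymath}
1+\sum_{n\geq1}\dim\Val^{\Sp(n)}\tau^n=\frac{1+2\tau+21\tau^2+21\tau^3+2\tau^4+\tau^5}{(1-\tau)^8}.
\end{displaymath}
An irreducible $\SO(4n)$-submodule of $\Val$ can contain a nonzero $\Sp(n)$-invariant valuation only if the first entry of its highest weight is $0,2,4$ or $6$.
\end{Theorem}

Give $p'_{ab}$ and $\rho_{ab}$ the charge $4-a-b$, give $\nu_{ab}$ the opposite charge, and give $s,c,\sigma$ the charge $0$. Set $T:=p'p_0^{-1}$.

\begin{Corollary} (Hadwiger-type theorem for $\Sp(n)\cdot\U(1)$ and $\Sp(n)\cdot\Sp(1)$)\\ \label{cor_hadwiger}
The basis elements of total charge $0$ form a basis of $\Val^{\Sp(n)\cdot\U(1)}$. A basis of $\Val^{\Sp(n)\cdot\Sp(1)}$ consists of the $t^ib$ satisfying \eqref{eq_range}, where $b$ is a monomial in $s,\tr T^2,\tr T^3$ multiplied by one of
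\begin{displaymath}
1,\quad c,\quad\sigma,\quad c\sigma,\quad \tr(T^rp_0\nu),\quad\tr(T^r\rho p_0^{-1})\qquad(r=0,1,2).
\end{displaymath}
In particular,
\begin{displaymath}
\dim\Val^{\Sp(n)\cdot\Sp(1)}=\binom{n+4}4+4\binom{n+2}4.
\end{displaymath}
\end{Corollary}

To describe the algebra, regard $t,x_a,y_a,z_a$ as free commuting variables of degree $1$, and $\beta_a,\gamma_a$ as free anticommuting variables of degree $\frac12$. Let $\B$ be the algebra they generate. It carries the derivations
\begin{equation}\label{eq_operators}
\begin{aligned}
d&=x\cdot\partial_\beta+y\cdot\partial_\gamma,& d'&=y\cdot\partial_\beta+z\cdot\partial_\gamma,\\
\iota&=2\beta\cdot\partial_x+\gamma\cdot\partial_y,& \iota'&=\beta\cdot\partial_y+2\gamma\cdot\partial_z,\\
\sE&=\beta\cdot\partial_\gamma+x\cdot\partial_y+2y\cdot\partial_z,& \sF&=\gamma\cdot\partial_\beta+2y\cdot\partial_x+z\cdot\partial_y.
\end{aligned}
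\end{equation}
The last two generate an action of $\SL_2$, which on double forms is the action on the pair $(\theta,\eta)$. We call its invariants {\bf symmetric} and write $\Av$ for the equivariant projection onto them. Put
\begin{gather*}
Q=d-t\iota',\qquad Q'=d'+t\iota,\qquad \Pi=QQ'+t,\\
\ell=t+x_1+y_2+z_3-(2\beta_1+\gamma_2)(\beta_2+2\gamma_3).
\end{gather*}
Let $\A\subset\B$ be the algebra of symmetric elements killed by $Q$ and $Q'$. Replacing $\phi_u$ by $\Pi u$ in Definition \ref{def_generators} gives elements $t,p,c,\nu,\rho,\sigma$ of $\A$.

\begin{Theorem} (Algebra structure of $\Val^{\Sp(n)}$)\\ \label{thm_algebra}
The algebra $\A$ is generated by these $21$ elements. Defining relations are
\begin{align}
c^2&=-4\det p-4t\tr(p\nu)-18t^2\sigma,\label{r1}\\
c\nu&=\adj(p+\rho)-\adj p-\adj\rho,\label{r2}\\
c\rho&=4p\nu p-2\tr(p\nu)\,p-4t\sigma p,\label{r3}\\
\tr(M\nu)^2&=2\sigma\tr(p\adj M),\label{r4}\\
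\tr(M\nu)\tr(M'\rho)&=c\sigma\tr(MM'),\label{r5}\\
\tr(M\rho)^2&=\sigma\left(4\tr(MpMp)-2\tr(Mp)^2\right),\label{r6}\\
\sigma\nu&=\sigma\rho=0,\qquad\sigma^2=0,\label{r7}
\end{align}
where $M,M'$ range over the complex symmetric $3\times3$ matrices. Sending each generator to the valuation of the same name induces an isomorphism of graded algebras
\begin{displaymath}
\A/\mathcal I_n\cong\Val^{\Sp(n)}.
\end{displaymath}
The ideal $\mathcal I_n$ is generated by the finitely many elements $\Pi\Av(f\ell^n)$, where $f$ is a monomial in $\beta,\gamma,x,y,z$ of degree at most $n+2$ in $x,y,z$.
\end{Theorem}

For instance, $f=1$ gives the relation $t^2+3s=0$ on $\h$ and $t^3+9ts+4c=0$ on $\h^2$. The isomorphism is $\Sp(1)$-equivariant, so the algebras of the other two groups are the invariant subalgebras described in Corollary \ref{cor_hadwiger}.

We turn to problem (iii), with $V$ and $N$ arbitrary for the moment. Let $\cP_{l,m}$ be the space of polynomials in $\xi,\theta,\eta$ of degree $m$ in $\xi$ and of bidegree $(l-1,l-1)$. For $m\ge2$ and $1\le l\le N/2$, it contains exactly one copy $\cH_{l,m}$ of the $\OO(N)$-module of traceless tensors with Young diagram $(m,2^{l-1})$. Let $H$ be the equivariant projection onto it, and put
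\begin{displaymath}
\psi^i(u):=t^i*\phi_{Hu},\qquad
a_{l,m}:=\frac{(N+2)(N+4)\cdots(N+2m-2)}{(N-2l)!\,(m+l-2)(N+m-l)\,\omega_N}.
\end{displaymath}
Using a second set of variables, let $\Psi_{l,m}$ be the component in $\cP_{l,m}\otimes\cP_{l,m}$ of
\begin{displaymath}
\Psi^G:=\int_G\exp\left(\langle\xi,g\xi'\rangle+\langle\theta,g\theta'\rangle+\langle\eta,g\eta'\rangle\right)dg.
\end{displaymath}
The measure on $\bar G=G\ltimes V$ is the product of the Haar probability measure and the Lebesgue measure.

\begin{Theorem} (Principal kinematic formula)\\ \label{thm_kin}
For each group $G$ in \eqref{eq_list} and compact convex sets $K,L$,
\begin{multline*}
\int_{\bar G}\chi(K\cap\bar gL)\,d\bar g=\int_{\overline{\SO(V)}}\chi(K\cap\bar gL)\,d\bar g\\
-\sum_{l,m}a_{l,m}\sum_{i=0}^{N-2l}(\psi^i\otimes\psi^{N-2l-i})(\Psi_{l,m})(K,L).
\end{multline*}
For the quaternionic groups, only $2\le l\le2n$ and $m=2,4,6$ contribute. If $Z$ is the $n\times n$ matrix $\xi\xi'^*+\theta\theta'^*+\eta\eta'^*$, then
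\begin{equation}\label{eq_bessel}
\Psi^{\Sp(n)}=\sum_{\mu}\frac{C_\mu(Z^*Z)}{4^{|\mu|}\,|\mu|!\,\prod_{(i,j)\in\mu}(2n-2i+j+1)},
\end{equation}
where $\mu$ runs over the partitions with at most $n$ rows. For the other two series, $\Psi^G$ is the average of \eqref{eq_bessel} over $\U(1)$ or $\Sp(1)$, acting on the primed variables.
\end{Theorem}

The $C_\mu$ are the quaternionic zonal polynomials (Jack parameter $\frac12$), normalized by $\sum_{|\mu|=k}C_\mu=(\re\tr)^k$. Only $|\mu|=l-1+\frac m2$ contributes to $\Psi_{l,m}$. All other kinematic formulas follow from Theorems \ref{thm_algebra} and \ref{thm_kin} by means of \eqref{eq_ftaig} below.

\section{Tools}

Let $G$ be a group from \eqref{eq_list}. The elements of $\Val^G$ are smooth, and they are even by \cite{be11}. The convolution of smooth valuations is characterized by
\begin{displaymath}
\vol(\cdot+A)*\vol(\cdot+B)=\vol(\cdot+A+B)
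\end{displaymath}
for smooth bodies $A,B$ of positive curvature. Taking the coefficient of $\chi$ in $\phi*\psi$ defines a perfect pairing on $\Val^G$. If $(\phi_i)$ and $(\phi^i)$ are dual bases, then by \cite{fu06,befu06}
\begin{equation}\label{eq_ftaig}
\begin{aligned}
\int_{\bar G}\phi(K\cap\bar gL)\,d\bar g&=\sum_i(\phi\cdot\phi_i)(K)\,\phi^i(L),\\
\int_G\phi(K+gL)\,dg&=\sum_i(\phi*\phi_i)(K)\,\phi^i(L).
\end{aligned}
\end{equation}

We say that an $\SO(N)$-module has {\it type} $(l,m)$ if it is a sum of modules with highest weight $(m,2,\ldots,2,0,\ldots,0)$, with $l$ nonzero entries. If $2l=N$, the last entry may have either sign.

\begin{Theorem} (Alesker--Bernig--Schuster, \cite{abs11})\\ \label{thm_abs}
The $\SO(N)$-module $\Val_{N-j}$ is multiplicity free. Its irreducible submodules are the trivial one and those of type $(l,m)$ with $m\ge2$ and $1\le l\le\min(j,N-j)$.
\end{Theorem}

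\begin{Theorem} (Bernig, \cite{be12})\\ \label{thm_stable}
For $n\ge k$, the dimension of $\Val_k^{\Sp(n)}$ is the coefficient of $\tau^k$ in
\begin{displaymath}
\frac{1-3\tau+6\tau^2-3\tau^3+\tau^4}{(1-\tau)^7(1+\tau)^3}=\frac{1+7\tau^3+7\tau^4+\tau^7}{(1-\tau)(1-\tau^2)^6}.
\end{displaymath}
\end{Theorem}

On double forms, let $\sE=\theta\cdot\partial_\eta$ and $\sF=\eta\cdot\partial_\theta$. Let $Q=\theta\cdot\nabla$ and $Q'=\eta\cdot\nabla$, where $\nabla$ is the Levi-Civita connection of $S$. These are the odd derivations with
\begin{displaymath}
Q(\xi,\theta,\eta)=(\theta,0,-t\xi),\qquad Q'(\xi,\theta,\eta)=(\eta,t\xi,0).
\end{displaymath}
On the forms \eqref{eq_variables}, the four operators agree with those defined on $\B$. In both settings $Qt=Q't=0$ and
\begin{gather*}
Q^2=-t\sE,\qquad Q'^2=t\sF,\qquad QQ'+Q'Q=t[\sE,\sF],\\
[\sE,Q']=Q,\qquad[\sF,Q]=Q'.
\end{gather*}
It follows that for symmetric $u$, the form $\Pi u=QQ'u+tu$ is symmetric and killed by $Q$ and $Q'$. Hence $\Pi(u\,\Pi v)=\Pi u\,\Pi v$ for symmetric $u,v$. On functions, $\Pi$ is the Hessian from Section \ref{sec_results}. Since $\Pi h_K$ is symmetric, $\phi_u=\phi_{\Av u}$.

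\begin{Lemma}\label{lem_forms}
Let $u,v$ be symmetric double forms. Then $\phi_u*\phi_v=\phi_{u\Pi v}$. If $\Pi u=0$ and $\phi_u$ has codegree $j<N$, then $\phi_u=0$.
\end{Lemma}

\proof
We reduce to mixed volumes as in \cite{kn23}. At each point, a symmetric form is a polynomial in symmetric forms of bidegree $(1,1)$. The latter are spanned by the $\Pi h_A$, with $A$ smooth and positively curved. Every smooth function is a combination of such $h_A$. A partition of unity therefore writes $u$ as a finite linear combination of forms $h_{A_1}\Pi h_{A_2}\cdots\Pi h_{A_j}$.

For such a form $u$, the expression of mixed volumes by mixed discriminants gives
\begin{displaymath}
\phi_u(K)=\partial_{\lambda_1}\cdots\partial_{\lambda_j}\big|_0\vol\Big(K+\sum\lambda_iA_i\Big),\qquad \Pi u=\Pi h_{A_1}\cdots\Pi h_{A_j}.
\end{displaymath}
This proves the first claim. The symmetry of mixed volumes gives
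\begin{displaymath}
(N-j)!\,\phi_u(K)=\int_Sh_K[\Pi u\,(\Pi h_K)^{N-j-1}],
\end{displaymath}
which proves the second.
\endproof

Apply the Hodge star of $\xi^\perp$ to the variables $\eta$, and substitute for $\theta$ and $\eta$ the differentials of the fibre and base coordinates on $V\times S$. This identifies double forms with translation invariant forms on $V\times S$ modulo the contact form $\alpha$. Up to signs, \eqref{eq_phi} becomes integration over the normal cycle, which yields \eqref{eq_polytope}. Also up to signs, the exterior derivative modulo $\alpha$ and $d\alpha$ is induced by $Q$, and multiplication by $d\alpha$ is $\sE$. Exactness at the last space of forms in the complex of \cite[Section 2]{be12} thus reads as follows.

\begin{Theorem} (Bernig, \cite{be12})\\ \label{thm_kernel}
Let $u$ be a $G$-invariant double form of bidegree $(j-1,j-1)$. Then $\phi_u=0$ if and only if $u=Qv+\sE v'$ for some $G$-invariant double forms $v,v'$.
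\end{Theorem}

We also need the fundamental theorems of invariant theory. They are statements about multilinear invariants, so they apply to anticommuting variables as well; compare \cite{howe89}.

\begin{Theorem} (Weyl, \cite{weyl})\\ \label{thm_fft}
Let $v_1,\ldots,v_r$ be vectors in $U$, each with commuting or with anticommuting coordinates. The polynomial $\Sp(n)$-invariants are generated by the $\Omega(v_i,v_j)$. The relations are generated by the Pfaffians $\Omega^{n+1}(v_{i_1},\ldots,v_{i_{2n+2}})$.
\end{Theorem}

Finally, let $\cP=\C[\xi]\otimes\Lambda(\theta,\eta)$. We give it the Fischer product, for which the monomials $\xi^{\mathbf k}\theta_I\eta_J$ in real orthonormal coordinates are orthogonal of squared norm $\mathbf k!$. The operators $d=\theta\cdot\partial_\xi$, $d'=\eta\cdot\partial_\xi$ and $\sE$ have the adjoints $\iota=\xi\cdot\partial_\theta$, $\iota'=\xi\cdot\partial_\eta$ and $\sF$. On the polynomials \eqref{eq_variables}, these six operators act by \eqref{eq_operators}. Their nonzero anticommutators are
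\begin{equation}\label{eq_anti}
\begin{gathered}
\{\iota,d\}=\deg_\xi+\deg_\theta,\qquad\{\iota',d'\}=\deg_\xi+\deg_\eta,\\
\{\iota',d\}=\sE,\qquad\{\iota,d'\}=\sF.
\end{gathered}
\end{equation}
All six preserve the ideal $\mathfrak g=(|\xi|^2,\langle\xi,\theta\rangle,\langle\xi,\eta\rangle,t)$, and hence also $\mathfrak g^\perp$. The space $\cH_{l,m}$ consists of the symmetric elements of $\cP_{l,m}\cap\mathfrak g^\perp$ killed by $\iota$ and $\iota'$ \cite{howe89,weyl}.

If $u\in\cP_{l,m}$ is symmetric and killed by $\iota,\iota'$, and if $b\in\cP_{l+1,m-2}$ is symmetric and killed by $d,d'$, then \eqref{eq_anti} gives
\begin{equation}\label{eq_inverse}
\begin{aligned}
\iota'\iota\,dd'u&=(m+l-1)(m+l-2)\,u,\\
dd'\,\iota'\iota b&=(m+l-1)(m+l-2)\,b.
\end{aligned}
\end{equation}
Both $dd'$ and $\iota'\iota$ preserve symmetry. The same identities hold in $\bar\B:=\C[\beta,\gamma,x,y,z]$, which is both a subalgebra of $\B$ and the quotient $\B/(t)$.

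\section{Construction of invariant valuations}

We begin with a computation that is valid for every $N$.

\begin{Proposition}\label{prop_pairing}
For $u,v\in\cH_{l,m}$, with $\langle u,v\rangle$ the Fischer product,
\begin{displaymath}
t^{N-2l}*\phi_u*\phi_{\bar v}=(-1)^l\,a_{l,m}^{-1}\,\langle u,v\rangle\,\chi.
\end{displaymath}
\end{Proposition}

\proof
We may take $v=u$. By Lemma \ref{lem_forms}, the left hand side is $\int_S[\bar u\,\Pi u\,t^{N-2l}]$. Since $\iota u=\iota'u=0$, the form $u$ is tangential, and it is traceless at each point. We claim that for every symmetric $f$ of bidegree $(l,l)$, with the pointwise hermitian product $(\cdot,\cdot)$,
\begin{equation}\label{eq_pointwise}
[\bar uf\,t^{N-2l}]=(-1)^{l-1}(N-2l)!\,(f,tu).
\end{equation}
The traceless symmetric forms of bidegree $(l-1,l-1)$ on $\xi^\perp$ are an irreducible $\OO(N-1)$-module. It occurs once among the $f$, through multiplication by $t$. So it suffices to check $f=tu$ and $u=\prod_{i<l}\zeta_i(\theta)\zeta_i(\eta)$, with orthonormal covectors $\zeta_i$ spanning an isotropic space. Then both sides equal $(-1)^{l-1}(N-2l+1)!$.

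Let $\|\cdot\|$ be the norm of $L^2(S)$, and denote adjoints by a star. We have $t^*u=0$. Also $Q^*u=0$, because $u$ is tangential, homogeneous and divergence free on $V$. From $[t^*,Q]=-Q'^*$ and $[t^*,Q']=Q^*$ we get $t^*QQ'u=-Q'^*Q'u$. Hence
\begin{displaymath}
\int_S(\Pi u,tu)=(N-2l+1)\|u\|^2-\|Q'u\|^2.
\end{displaymath}

The form $Q'u$ is the tangential part of $d'u$. By \eqref{eq_anti}, $\iota d'u=0$ and $\iota'd'u=(m+l-1)u$. Therefore
\begin{displaymath}
\|Q'u\|^2=\|d'u\|^2-(m+l-1)^2\|u\|^2,\qquad\langle d'u,d'u\rangle=(m+l-1)\langle u,u\rangle.
\end{displaymath}
The coefficients of $u$ and $d'u$ are harmonic polynomials. A harmonic polynomial $h$ of degree $k\geq1$ satisfies
\begin{displaymath}
\|h\|^2=\frac{\omega_N\langle h,h\rangle}{(N+2)\cdots(N+2k-2)}.
\end{displaymath}
It follows that $\|Q'u\|^2=(m+l-1)(N+m-l-1)\|u\|^2$, and so
\begin{displaymath}
\int_S(\Pi u,tu)=-(m+l-2)(N+m-l)\|u\|^2.
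\end{displaymath}
Together with \eqref{eq_pointwise}, this is the assertion.
\endproof

In particular, $u\mapsto t^i*\phi_u$ is injective on $\cH_{l,m}$ for $i\le N-2l$. Theorem \ref{thm_abs} now gives
\begin{equation}\label{eq_decomposition}
\Val_{N-j}^G=\C t^j\oplus\bigoplus_{\substack{1\le l\le\min(j,N-j)\\ m\ge2}}t^{j-l}*\phi(\cH^G_{l,m}).
\end{equation}
We order the types lexicographically, with the trivial type lowest.

\begin{Lemma}\label{lem_triangular}
For $u\in\cP_{l,m}$, the valuation $\phi_u-\phi_{Hu}$ contains only types lower than $(l,m)$.
\end{Lemma}

\proof
A type $(l',m')$ in $\Val_{N-l}$ has $l'\le l$. The space $\cP_{l,m}$ consists of tensors of rank $m+2l-2$. So it contains no type $(l,m')$ with $m'>m$, and its part of type $(l,m)$ is $\cH_{l,m}$.
\endproof

We next study $\A$. Let $\bar\A\subset\bar\B$ be the algebra of symmetric elements killed by $d$ and $d'$. Reduction modulo $t$ is a map $b\mapsto\bar b$ from $\A$ to $\bar\A$ with kernel $t\A$. Let $\bar\A_{l,m}$ be the part of degree $l$ which has degree $m-2$ in $\beta,\gamma$.

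Suppose that $u\in\bar\B$ is symmetric, killed by $\iota,\iota'$, of degree $l-1$, and of degree $m$ in $\beta,\gamma$. Then \eqref{eq_anti} gives
\begin{equation}\label{eq_Pi}
\Pi u=dd'u-(m+l-2)\,tu.
\end{equation}
This applies to $q$, $w$, $\adj q$, $wq$ and $\det q$. If $X$ is the matrix with columns $x,y,z$, we obtain
\begin{displaymath}
p=Xp_0X^T-2tq,\qquad c=\det X-tw.
\end{displaymath}
The elements $\bar\nu,\bar\rho,\bar\sigma$ are homogeneous in $X$ of degrees $2,3,2$.

Let $\ev$ be the substitution $X=\Id$, $\gamma_2=\gamma_3=0$. Its values on $\A$ lie in the $\C[t]$-span of $1$ and
\begin{displaymath}
e_i=\beta_i\gamma_1,\qquad (f_1,f_2,f_3)=(\beta_2\beta_3,\beta_3\beta_1,\beta_1\beta_2),\qquad\upsilon=\beta_1\beta_2\beta_3\gamma_1.
\end{displaymath}
These satisfy $e_if_j=\delta_{ij}\upsilon$, and all other products vanish. At $X=\Id$ we have
\begin{equation}\label{eq_at_id}
\begin{gathered}
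d=\partial_{\beta_1}+\partial_{\gamma_2},\qquad d'=\partial_{\beta_2}+\partial_{\gamma_3},\\
w=\beta_3\gamma_1-\beta_1\gamma_3-\beta_1\beta_2-\gamma_2\gamma_3.
\end{gathered}
\end{equation}
For $\{a,b,k\}=\{1,2,3\}$ one has $\frac23(\adj q)_{kk}=q_{aa}q_{bb}$ and $\frac23(\adj q)_{ab}=-q_{ab}q_{kk}$. Also $\frac13\det q=q_{11}q_{22}q_{33}$. Inserting these into \eqref{eq_Pi} gives
\begin{equation}\label{eq_table}
\begin{gathered}
\ev p=p_0-t\begin{pmatrix}2e_1&e_2&e_3\\e_2&0&0\\e_3&0&0\end{pmatrix},\quad
\ev\nu=\frac12\begin{pmatrix}2f_1&f_2&f_3-e_3\\f_2&2e_3&-e_2\\f_3-e_3&-e_2&2e_1\end{pmatrix},\\
\ev\rho=\begin{pmatrix}e_1&e_2&e_3+3t\upsilon\\e_2&e_3+f_3&-f_2\\e_3+3t\upsilon&-f_2&f_1\end{pmatrix},\quad
\begin{aligned}\ev c&=1-t(e_3-f_3),\\ \ev\sigma&=\upsilon.\end{aligned}
\end{gathered}
\end{equation}

The following lemma explains the weights.

\begin{Lemma}\label{lem_weight}
The reduced monomials are linearly independent in $\bar\A$. If $b$ is a nonzero linear combination of them, then the degree of $b(X+\tau\Id)$ in $\tau$ is the largest weight occurring in $b$.
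\end{Lemma}

\proof
Each of $\bar s,\bar c,\bar\nu,\bar\rho,\bar\sigma$ is homogeneous in $X$, of degree equal to its weight. Its leading coefficient in $\tau$ is therefore its value at $X=\Id$. The matrix $\bar p'$ vanishes at $\Id$, so $\bar p'(X+\tau\Id)$ has degree $1$ in $\tau$. The leading coefficient is the trace-free part of $Xp_0+p_0X^T$, whose five relevant entries are independent linear forms in $X$.

Take the coefficient of $\tau^{\wt}$ in a reduced monomial and set $\gamma_2=\gamma_3=0$. By \eqref{eq_table}, we get a monomial in these five linear forms, multiplied by
\begin{itemize}
\item $1$, if the last factor is $1$ or $c$;
\item an entry of $\ev\bar\nu$ or $\ev\bar\rho$, if the last factor is $\nu_{ab}$ or $\rho_{ab}$;
\item $\upsilon$, if the last factor is $\sigma$ or $c\sigma$.
\end{itemize}
Fix the weight and the monomial in $p'$. In each of the three cases, parity selects one of the two alternatives, and the exponent of $s$ is then determined. The six entries of $\ev\bar\nu$ are linearly independent, and so are those of $\ev\bar\rho$. Hence the leading coefficients of the reduced monomials of a given weight are linearly independent. Both claims follow.
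\endproof

Let $\partial:=\partial_{x_1}+\partial_{y_2}+\partial_{z_3}$ be the derivative in the direction $\Id$.

\begin{Proposition}\label{prop_key}
For $1\le l\le2n$ and $m\ge2$, the map $b\mapsto H(\iota'\iota b)$ is an isomorphism
\begin{displaymath}
\{b\in\bar\A_{l,m}:\partial^{n+1}b=0\}\longrightarrow\cH_{l,m}^{\Sp(n)}.
\end{displaymath}
\end{Proposition}

\proof
Apply Theorem \ref{thm_fft} to $\xi^1,\xi^2,\theta^1,\theta^2,\eta^1,\eta^2$. Their $19$ symplectic products span the same space as the $4$ generators of $\mathfrak g$ and the $15$ generators of $\bar\B$. Substitution of \eqref{eq_variables}, followed by orthogonal projection to $\mathfrak g^\perp$, thus maps $\bar\B$ onto $(\mathfrak g^\perp)^{\Sp(n)}$. This map commutes with the six operators \eqref{eq_operators}. Its kernel $\bar\cJ$ is generated by the Pfaffians, reduced modulo $\mathfrak g$.

A Pfaffian is alternating in the arguments $\xi^1,\xi^2$ and symmetric in the other arguments. By polarization, the Pfaffians are spanned by
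\begin{displaymath}
\Omega^{n+1}(\zeta,\ldots,\zeta),\quad\Omega^{n+1}(\xi^i,\zeta,\ldots,\zeta),\quad\Omega^{n+1}(\xi^1,\xi^2,\zeta,\ldots,\zeta),
\end{displaymath}
where $\zeta$ is a generic linear combination of $\theta^1,\theta^2,\eta^1,\eta^2$. Up to scaling and $\SL_2$, we may take $\zeta=\theta^1+\eta^2$. Then
\begin{displaymath}
\iota\zeta=\xi^1,\qquad\iota'\zeta=\xi^2,\qquad\Omega(\zeta,\zeta)=t+\ell_0,\quad\text{where }\ell_0:=x_1+y_2+z_3.
\end{displaymath}
Hence $\bar\cJ$ is generated by the $\SL_2$-translates of
\begin{equation}\label{eq_null_relations}
\ell_0^{n+1},\quad\iota(\ell_0^{n+1}),\quad\iota'(\ell_0^{n+1}),\quad\iota\iota'(\ell_0^{n+1}).
\end{equation}

An element of $\cH_{l,m}^{\Sp(n)}$ lifts to a symmetric $u\in\bar\B$. By \eqref{eq_inverse}, the element $b=dd'u\in\bar\A_{l,m}$ is sent to a nonzero multiple of it. So $b\mapsto H(\iota'\iota b)$ maps $\bar\A_{l,m}$ onto $\cH_{l,m}^{\Sp(n)}$. Again by \eqref{eq_inverse}, the kernel is $\bar\A_{l,m}\cap\bar\cJ$.

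Give $\bar\B$ the Fischer product with orthogonal generators, where $x_a,z_a$ have squared norm $k_a$, and $y_a,\beta_a,\gamma_a$ have squared norm $k_a/2$, with $(k_1,k_2,k_3)=(1,2,1)$. Then the adjoints of $d,d',\sE$ are $\iota,\iota',\sF$, and the adjoint of multiplication by $\ell_0$ is $\partial$. The graded ideal $\bar\cJ$ is stable under all six operators. Therefore $\bar\A_{l,m}$ is the direct sum of its intersections with $\bar\cJ$ and $\bar\cJ^\perp$.

An element $b$ lies in $\bar\cJ^\perp$ if and only if it is killed by the adjoints of multiplication by the generators of $\bar\cJ$. For \eqref{eq_null_relations}, these adjoints are $\partial^{n+1}$ and its iterated graded commutators with $d$ and $d'$. If $b\in\bar\A$, then $b$ is $\SL_2$-invariant and $db=d'b=0$. All conditions then reduce to $\partial^{n+1}b=0$.
\endproof

\begin{Corollary}\label{cor_stable_basis}
The reduced monomials $b$ form a basis of $\bar\A$, and the $t^ib$, $i\geq0$, form a basis of $\A$.
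\end{Corollary}

\proof
Fix $l\geq1$ and take $n$ large. By Proposition \ref{prop_key} and \eqref{eq_decomposition}, the part of $\bar\A$ of degree $l$ has dimension
\begin{displaymath}
\sum_m\dim\cH_{l,m}^{\Sp(n)}=\dim\Val_l^{\Sp(n)}-\dim\Val_{l-1}^{\Sp(n)}.
\end{displaymath}
By Theorem \ref{thm_stable}, this is the coefficient of $\tau^l$ in $(1+7\tau^3+7\tau^4+\tau^7)/(1-\tau^2)^6$. That is also the number of reduced monomials of degree $l$. Lemma \ref{lem_weight} gives the first claim. The second follows by induction on the degree, since $\A/t\A$ embeds into $\bar\A$.
\endproof

In particular, every element of $\A$ of positive degree is $\Pi u$ for some symmetric $u\in\B$. Define
\begin{displaymath}
\Theta_n:\A\to\Val^{\Sp(n)},\qquad 1\mapsto\vol,\quad\Pi u\mapsto\phi_u.
\end{displaymath}
By Lemma \ref{lem_forms}, this is well defined in degrees other than $4n$. Suppose that $\Pi u=0$ in degree $4n$. The lemma shows that $\phi_u$ vanishes on $\h^{n+1}$. By \eqref{eq_polytope}, its value on the unit cube of the last coordinate line $\h$ is the constant $\phi_u$ on $\h^n$, so this constant is zero as well. By the same lemma, $\Theta_n$ is a morphism of algebras.

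\proof[Proof of Theorem \ref{thm_hadwiger}]
Let $b\neq1$ be a reduced monomial of weight at most $n$ and of degree $l$. Then $2\le l\le2n$. We have $\bar b\in\bar\A_{l,m}$, where $m=2$ for the last factors $1,c$, $m=4$ for $\nu_{ab},\rho_{ab}$, and $m=6$ for $\sigma,c\sigma$. Put
\begin{displaymath}
u_b:=\frac{\iota'\iota\bar b}{(m+l-1)(m+l-2)}.
\end{displaymath}
By \eqref{eq_inverse} and \eqref{eq_Pi}, $b-\Pi u_b\in t\A$. Valuations of codegree $l-1$ contain only types lower than $(l,m)$. Lemma \ref{lem_triangular} thus gives
\begin{displaymath}
\Theta_n(t^ib)=t^i*\phi_{Hu_b}+\text{invariant valuations of lower type}.
\end{displaymath}
By Corollary \ref{cor_stable_basis} and Lemma \ref{lem_weight}, the reduced monomials of weight at most $n$ are a basis of $\bar\A\cap\ker\partial^{n+1}$. By Proposition \ref{prop_key}, the corresponding $Hu_b$ form bases of the spaces $\cH_{l,m}^{\Sp(n)}$. In particular, these spaces vanish unless $m=2,4,6$. Comparison with \eqref{eq_decomposition} proves the statement on the basis and the statement on highest weights.

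To count the basis, put $\Phi(\tau,\lambda):=\sum_b\tau^{\wt b}\lambda^{4\wt b-2\deg b}$, summed over all reduced monomials. By \eqref{eq_range}, the generating function of the dimensions is
\begin{equation}\label{eq_count}
\frac{1+3\tau}{(1-\tau)^2}\,\Phi(\tau,1)+\frac1{1-\tau}\,\partial_\lambda\Phi(\tau,1).
\end{equation}
It remains to insert
\begin{equation}\label{eq_Phi_series}
\Phi=\frac{(1+\tau^2)(1+\tau^3\lambda^6)+6(\tau^2\lambda^2+\tau^3\lambda^4)}{(1-\tau)^5(1-\tau^2\lambda^4)}.
\end{equation}
\endproof

\proof[Proof of Corollary \ref{cor_hadwiger}]
The span in $\A$ of the reduced monomials of a given weight and degree is stable under $\Sp(1)$, and $\Theta_n$ is equivariant. So we only have to take invariants. Each monomial is an eigenvector of $\U(1)$, with character given by its charge.

Under $\Sp(1)$, the matrices $T$, $p_0\nu$ and $\rho p_0^{-1}$ are self-adjoint and transform by conjugation with $\SO(3)$, and $T$ is trace-free. The invariant polynomials in $T$ are $\C[\tr T^2,\tr T^3]$. The equivariant polynomial maps from $T$ to self-adjoint matrices are a free module over this ring with basis $1,T,T^2$. This gives the stated basis.

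To count it, replace $6$ by $1+\tau+\tau^2$ and $(1-\tau)^5$ by $(1-\tau^2)(1-\tau^3)$ in \eqref{eq_Phi_series}. Then \eqref{eq_count} becomes $(1+4\tau^2)/(1-\tau)^5$.
\endproof

\section{Algebra structure and kinematic formulas}

\proof[Proof of Theorem \ref{thm_algebra}]
{\it The relations.} The group $\GL_3$ acts on $\B$ through the index $a$ and preserves $\A$. Under $g\in\GL_3$, the generators $p,c,\nu,\rho,\sigma$ become
\begin{displaymath}
gpg^T,\quad(\det g)\,c,\quad(\det g)^2g^{-T}\nu g^{-1},\quad(\det g)\,g\rho g^T,\quad(\det g)^2\sigma.
\end{displaymath}
Hence in each of \eqref{r1}--\eqref{r7}, the differences of the two sides span a $\GL_3$-submodule of $\A$.

A submodule on which $\ev$ vanishes is zero. Indeed, take a nonzero element, and let $b\in\bar\A$ be its lowest nonzero coefficient with respect to $t$. After applying an element of $\GL_3$, we may assume that $b$ is nonzero at $X=\Id$. By \eqref{eq_at_id}, its value there is a polynomial in $\gamma_1,\beta_1-\gamma_2,\beta_2-\gamma_3,\beta_3$. So $\ev b\ne0$.

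It therefore suffices to check the relations on \eqref{eq_table}. Omitting $\ev$, we find
\begin{gather*}
c^2=1-2t(e_3-f_3)-2t^2\upsilon,\qquad\det p=-\tfrac14-te_3,\\
\tr(p\nu)=\tfrac12(3e_3-f_3)-4t\upsilon,
\end{gather*}
which gives \eqref{r1}. Both sides of \eqref{r2} equal
\begin{displaymath}
\nu+t\upsilon\begin{pmatrix}0&0&-1\\0&1&0\\-1&0&0\end{pmatrix}.
\end{displaymath}
Relation \eqref{r3} follows from $\sigma p=\upsilon p_0$, the value of $\tr(p\nu)$, and
\begin{gather*}
c\rho=\rho+t\upsilon\begin{pmatrix}0&0&1\\0&0&0\\1&0&0\end{pmatrix},\\
4p\nu p=\begin{pmatrix}e_1&e_2&\frac12(f_3-e_3)+7t\upsilon\\e_2&4e_3-4t\upsilon&-f_2\\\frac12(f_3-e_3)+7t\upsilon&-f_2&f_1\end{pmatrix}.
\end{gather*}
The two sides of \eqref{r4}, \eqref{r5} and \eqref{r6} have the respective common values
\begin{gather*}
2\upsilon(M_{11}M_{33}-M_{12}M_{23}+M_{13}M_{22}-M_{13}^2),\qquad\upsilon\tr(MM'),\\
2\upsilon(M_{11}M_{33}-4M_{12}M_{23}+2M_{13}M_{22}+M_{22}^2).
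\end{gather*}
The products in \eqref{r7} vanish because they have degree greater than $4$ in four anticommuting variables.

These relations reduce any polynomial in the generators to a $\C[t,p]$-linear combination of $1,c,\nu_{ab},\rho_{ab},\sigma,c\sigma$. By Corollary \ref{cor_stable_basis}, they are defining relations.

{\it The ideal.} By Theorem \ref{thm_hadwiger}, the map $\Theta_n$ is onto, and it is injective in degrees at most $n$. Let $\cJ_n$ be the kernel of the map from $\B$ to the double forms on the sphere of $\h^n$.

Fix $\xi\in S$, so that $\Omega(\xi^1,\xi^2)=\frac12$. Let $U'$ be the symplectic complement of $\xi^1,\xi^2$; the stabilizer $\Sp(n-1)$ of $\xi$ acts on it. The components of $\theta^i,\eta^i$ in the plane of $\xi^1,\xi^2$ are given by the six free variables $\beta,\gamma$. The ten symplectic products of their components in $U'$ form, up to quadratic terms in $\beta,\gamma$, a basis of the span of $t,x,y,z$. For $\zeta=\theta^1+\eta^2$, with component $\zeta'$ in $U'$,
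\begin{displaymath}
\Omega(\zeta',\zeta')=\Omega(\zeta,\zeta)-4\Omega(\xi^1,\zeta)\Omega(\xi^2,\zeta)=\ell.
\end{displaymath}
Apply Theorem \ref{thm_fft} to $U'$, and polarize as in Proposition \ref{prop_key}. It follows that $\B$ maps onto the $\Sp(n)$-invariant double forms, and that $\cJ_n$ is generated by the $\SL_2$-translates of $\ell^n$. Hence $\Av\cJ_n=\Av(\B\ell^n)$.

Clearly $\Pi\Av\cJ_n\subset\ker\Theta_n$. Conversely, let $u\in\B$ be symmetric and homogeneous with $\phi_u=0$ on $\h^n$. By Theorem \ref{thm_kernel},
\begin{displaymath}
u=Qv+\sE v'+u',\qquad v,v'\in\B,\quad u'\in\cJ_n.
\end{displaymath}
(If $\deg u\ge4n$, take $u'=u$.) By the same theorem, $\Theta_{k}(\Pi\Av Qv)=\phi_{Qv}=0$ for all $k$. Taking $k$ large gives $\Pi\Av Qv=0$. Since $\Av\sE v'=0$, we obtain $\Pi u=\Pi\Av u'$. Thus
\begin{displaymath}
\ker\Theta_n=\Pi\Av(\B\ell^n).
\end{displaymath}

The map $\Pi\Av$ is $\A$-linear. We have $p=Xp_0X^T-2tq$, and the entries of $Xp_0X^T$ generate the $\OO(3)$-invariants of the three rows of $X$. By induction on the degree in $X$, the $\C[t,p]$-module $\B$ is generated by products $gh$, where $g$ is a monomial in $\beta,\gamma$ and $h$ is a homogeneous $\OO(3)$-harmonic polynomial in $X$. The traceless tensors of $\OO(3)$ of rank $k\ge4$ have diagram $(k)$ or $(k-1,1)$. So if $h$ has degree $k\ge4$, it involves only $\SL_2$-modules of spin at least $k-1$. On the other hand, $g\ell^n$ involves only spins at most $n+\frac32$. Hence $\Av(gh\ell^n)=0$ for $k>n+2$, and $\ker\Theta_n=\mathcal I_n$.
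\endproof

\proof[Proof of Theorem \ref{thm_kin}]
Let $u$ run through orthonormal bases of the spaces $\cH_{l,m}^G$. By \eqref{eq_decomposition}, the $t^j$ and the $t^i*\phi_u$, $0\le i\le N-2l$, form a basis of $\Val^G$. Different types are orthogonal for the convolution pairing, and $t^N=N!\,\omega_N\chi$. By Proposition \ref{prop_pairing}, the dual basis consists of
\begin{displaymath}
\frac{t^{N-j}}{N!\,\omega_N}\qquad\text{and}\qquad(-1)^la_{l,m}\,t^{N-2l-i}*\phi_{\bar u}.
\end{displaymath}
Insert these bases into \eqref{eq_ftaig}. The powers of $t$ give the principal kinematic formula of $\SO(V)$.

The component in $\cP_{l,m}\otimes\cP_{l,m}$ of $\exp(\langle\xi,\xi'\rangle+\langle\theta,\theta'\rangle+\langle\eta,\eta'\rangle)$ is
\begin{displaymath}
(-1)^{l-1}\sum\frac1{\mathbf k!}\,\xi^{\mathbf k}\theta_I\eta_J\otimes\xi^{\mathbf k}\theta_I\eta_J,
\end{displaymath}
the sign coming from reordering the anticommuting variables. Up to this sign, it is the reproducing kernel of $\cP_{l,m}$. Averaging over $G$ and projecting gives
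\begin{displaymath}
(H\otimes H)\Psi_{l,m}=(-1)^{l-1}\sum_uu\otimes\bar u.
\end{displaymath}
This proves the formula. The range of $l$ and $m$ for the quaternionic groups was found in the proof of Theorem \ref{thm_hadwiger}.

For $G=\Sp(n)$, the exponent in $\Psi^G$ is $\re\tr(Z^*g)$. For a quaternionic matrix $Z$, the integral of $\exp\re\tr(Z^*g)$ over $\Sp(n)$ is the Bessel function ${}_0F_1(2n;\frac14Z^*Z)$, whose zonal expansion is \eqref{eq_bessel}; see \cite[Chapters XV and XVI]{fako94}. In each degree this is a polynomial identity in the real coordinates of $Z$. The coordinates of our $Z$ are even, hence commute, and the identity applies. The last statement of the theorem is clear.
\endproof

As an example, we evaluate the terms of codegree $2$ for $n\ge2$. For a real $2$-plane $W\subset\h^n$, let $k=k(W)\in\R^3$ be the values of the three real K\"ahler forms on an orthonormal basis. Let $\tilde q$ be defined like $q$, using these forms. On $S$, the elements of $\cH_{2,2}^{\Sp(n)}$ are
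\begin{displaymath}
u_M=\tr(M\tilde q)-\frac{\tr M}{N-1}\,t,\qquad M=M^T.
\end{displaymath}
For real $M$, we have $(u_M,u_M)=\tr M^2-(\tr M)^2/(N-1)$. By \eqref{eq_polytope}, the Klain functions of $\phi_{u_M}$ at $W^\perp$ and of $t^{N-4}*\phi_{u_M}$ at $W$ are $k^TMk-\tr M/(N-1)$ multiplied by $2\pi$ and by $2(N-4)!\,\omega_{N-2}$, respectively. With $k'=k(W')$, this yields
\begin{multline*}
\int_{\Sp(n)}|\cos(W,gW')|\,dg=\frac1{N-1}+\frac1N\Big(\langle k,k'\rangle^2-\frac13|k|^2|k'|^2\Big)\\
+\frac{N-1}{3N(N-4)}\Big(|k|^2-\frac3{N-1}\Big)\Big(|k'|^2-\frac3{N-1}\Big).
\end{multline*}
Averaging over $\Sp(1)$ removes the middle term. For $N=8$, the result agrees with the corresponding terms of \cite[Theorem 1]{beso17}.

We close with two remarks.
\begin{itemize}
\item It was asked in \cite{be11} whether all invariant valuations of the groups \eqref{eq_list} have constant coefficients. Such valuations are an equivariant image of $\Lambda(V\oplus V)^*$, so their highest weights have entries at most $2$. For every $n\ge2$, the $\Sp(n)\cdot\Sp(1)$-invariant valuation $\tr(p_0\nu)$ has a nonzero component of type $(3,4)$. The answer is therefore negative for all three series. For $n=2$ this can already be read off from \cite{beso14}.
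\item In two respects our results are less sharp than the unitary ones. The generating set of $\mathcal I_n$ is not claimed to be minimal. Theorem \ref{thm_kin} is a finite formula without matrix inversion, but it involves the classical trace-free projection $H$. We have not reduced its coefficients in the monomial basis to closed expressions like those of \cite{befu11}.
\end{itemize}

\end{document}
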